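\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\gm}{\mathbb{G}_{\textup{m}}}
\newcommand{\ga}{\mathbb{G}_{\textup{a}}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\hdr}{H_{\textup{dR}}}
\newcommand{\hr}{H_{\textup{rig}}}
\newcommand{\an}{\textup{an}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\pair}[1]{\langle #1 \rangle}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

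\begin{document}
\title{The non-vanishing of $p$-adic heights for some refinement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

In~\cite{Sch}, Schneider attached a $p$-adic height pairing to an abelian
variety with good ordinary reduction and conjectured that it is
non-degenerate. By the work of Coleman and Gross, Zarhin and
Nekov\'a\v r~\cite{CG,Zar,Nek}, there is such a pairing at any prime of good
reduction, once a complement to the Hodge filtration is chosen. The complements
relevant to $p$-adic $L$-functions are the Frobenius stable ones, and
Schneider's pairing comes from one of these.

Even for a Mordell-Weil group of rank one, it has been an open problem whether
any of the Frobenius stable choices gives a non-zero pairing. A positive answer
is known for elliptic curves over $\Q$ with complex multiplication, by
Bertrand~\cite{Ber}, and for elliptic curves over $\Q$ at supersingular primes
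(see the introduction to~\cite{BD}). For ordinary newforms of weight two and
analytic rank one, B\"uy\"ukboduk, Pollack and Sasaki~\cite{BPS} showed that one
of the two pairings is non-zero. In the non-ordinary case this follows
from~\cite{AKS} and the non-vanishing of logarithms in~\cite{BSW}. These results
all concern two-dimensional Galois representations. In this note we treat
abelian varieties of any dimension, with no need for extra endomorphisms.

Fix an embedding $\Qb\subset\Qb_p$. Let $A$ be an abelian variety of dimension
$g$ over $\Q$, with a polarization $\lambda$ and with good reduction $A_s$ at
$p$. Let $A^\natural$ be its universal vector extension. The space
$D=\Lie(A^\natural)\otimes\Qb_p$, dual to $\hdr^1(A)\otimes\Qb_p$, carries the
following structures.
\begin{itemize}
\item A symplectic form $\pair{~,~}$, induced by $\lambda$.
\item The Hodge subspace $F$, which is Lagrangian, with quotient
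  $\ft=\Lie(A)\otimes\Qb_p$.
\item A semisimple action of the Frobenius endomorphism $\pi$ of $A_s$, which
  multiplies the form by $p$.
\end{itemize}
By a \emph{refinement} we mean a $\pi$-stable Lagrangian complement $W$ to $F$.
Each refinement gives a cyclotomic height pairing
\begin{equation*}
  h_W: A(\Q)\times A(\Q)\to \Qb_p\;.
\end{equation*}
For $P\in A(\Q)$ let $A_P$ be the identity component of the Zariski closure of
$\Z P$. We will prove:

\begin{theorem}\label{mainthm}
  Let $P\in A(\Q)$ have infinite order. Suppose that $A_P$ does not have both
  complex multiplication over $\Qb$ and ordinary reduction at $p$. Then the
  function $W\mapsto h_W(P,P)$ on the set of refinements is not constant. In
  particular $h_W(P,P)\ne 0$ for some refinement $W$, and if $A(\Q)$ has rank
  one, then this $h_W$ is non-degenerate modulo torsion.
\end{theorem}

By restriction of scalars the theorem applies over any number field in which $p$
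is unramified. It falls short of Schneider's conjecture in rank one, because it
does not tell us which refinement works. It also says nothing in the excluded
case, which for elliptic curves is covered by Bertrand's theorem.

The argument has two parts. In Section~\ref{sec:height} we recall how the height
varies with $W$, and in Section~\ref{sec:compare} we show that if it does not
vary, then $\log P$ lies in a small direct summand of the filtered Frobenius
module $D$. This summand is not known to be defined over $\Qb$, so the analytic
subgroup theorem does not apply to it. Instead, we use $p$-adic integration in
Section~\ref{sec:subgroup} to construct an analytic subgroup containing many
torsion points of order prime to $p$. These points take the place of periods in
the transcendence argument of Section~\ref{sec:bound}, and
Section~\ref{sec:end} concludes. The counting in the transcendence argument
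follows Waldschmidt's algebraic subgroup theorem~\cite{Wal}, and we carry it out
with Laurent's interpolation determinants~\cite{Lau}.

\section{The height attached to a refinement}
\label{sec:height}

We write $\ov{X}$ for the image in $\ft$ of a subspace $X$ of $D$, and similarly
for vectors. Put $y=\log P\in\ft$. For a complement $W$ to $F$, let $y_W\in W$
be the lift of $y$.

Let $G$ be the extension of $A$ by $\gm$ classified by $\lambda(P)$, and lift
$P$ to $\tilde P\in G(\Q)$. The Tate module of the resulting $1$-motive is a
mixed extension in the sense of~\cite{Nek}, and it breaks $h_W(P,P)$ into local
terms. Only the term at $p$ involves $W$. The analogue $D(G)$ of $D$ for $G$ is
an extension of $D$ by $\Lie\gm$, and for weight reasons it has a unique
Frobenius equivariant section $s$. Up to sign, the term at $p$ is
\begin{equation*}
  \log\tilde P-s(y_W)\in \Lie\gm\subset \Lie G\;.
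\end{equation*}
For Jacobians, this is the description through generalized Jacobians by which
Besser~\cite{Bes} identified the pairings of~\cite{CG} and~\cite{Nek}.

The map $F\to\Lie G$ induced by $s$ lands in $\Lie\gm$, and this linear form is
the extension class of the filtered Frobenius module $D(G)$.
By~\cite[Example~3.10.1]{BK} it is the logarithm of $\lambda(P)$, that is,
$\pm\pair{~\cdot~,y}$. Applying it to $y_{W'}-y_W\in F$ gives the familiar
formula (compare~\cite{AKS})
\begin{equation}\label{difference}
  h_{W'}(P,P)-h_W(P,P)=\pm\pair{y_{W'},y_W}\;.
\end{equation}

Since $\pi$ is a semisimple similitude, $D$ has a symplectic basis of
eigenvectors. Refinements therefore exist, by the following standard fact.

\begin{lemma}\label{exists}
  Let $e_1,\ldots,e_g,f_1,\ldots,f_g$ be a symplectic basis of $D$. For some
  subset $I$, the $e_i$ with $i\in I$ and the $f_j$ with $j\notin I$ span a
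  complement to $F$.
\end{lemma}
\begin{proof}
Take $I$ maximal such that the $\ov{e}_i$, $i\in I$, are independent. For
$j\notin I$, the space $F$ contains a vector $e_j+\sum_{i\in I}c_ie_i$. A vector
of $F$ in the stated span is orthogonal to all of these, so it involves no
$f_j$. It is then $0$ by the choice of $I$.
\end{proof}

By Poincar\'e reducibility, $D$ is the orthogonal sum of the spaces attached to
$A_P$ and to a complementary abelian subvariety, compatibly with $F$ and $\pi$.
Fixing a refinement of the second summand and using \eqref{difference}, we
reduce Theorem~\ref{mainthm} to the case $A=A_P$. From now on we assume that
\emph{$\Z P$ is Zariski dense in $A$}.

\section{Comparing the refinements}
\label{sec:compare}

This section is linear algebra, in the spirit of the connectivity theory of
matroids.

\begin{proposition}\label{split}
  Suppose that $h_W(P,P)$ is the same for all refinements $W$. Then
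  $D=X\oplus X'$, where $X$ and $X'$ are sums of full eigenspaces of $\pi$ and
  \begin{equation}\label{splitting}
    \dim X\le g\;,\qquad \ft=\ov{X}\oplus\ov{X'}\;,\qquad y\in\ov{X}\;.
  \end{equation}
\end{proposition}

For a symplectic basis $b=(b_1,\ldots,b_{2g})$ of eigenvectors and a set $S$ of
indices, put
\begin{equation*}
  \nu_b(S)=\rk\bigl(\{y\}\cup\{\ov{b}_i: i\in S\}\bigr)
  +\rk\{\ov{b}_i:i\notin S\}\;.
\end{equation*}
This function of $S$ is submodular and at least $g$. Hence the sets with
$\nu_b(S)=g$ are closed under intersection.

\begin{lemma}\label{onebasis}
  Under the assumption of Proposition~\ref{split}, for each $b$ there is a set
  $S$ with $|S|\le g$ and $\nu_b(S)=g$.
\end{lemma}
\begin{proof}
By Lemma~\ref{exists} we may name the basis vectors $e_i,f_i$, up to signs, so
that the $e_i$ span a refinement $W$. Then $F$ has a basis
$f_i+\sum_{j=1}^gM_{ij}e_j$ with $M$ symmetric. Add a row and a column of index
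$0$ to $M$ by setting $M_{00}=0$ and $M_{0i}=M_{i0}=y_i$, where
$y_W=\sum y_ie_i$. Write $M_I$ for principal submatrices.

If $I\subset\{1,\ldots,g\}$ and $\det M_I\neq0$, then replacing $e_i$ by $f_i$
for $i\in I$ gives another refinement $W'$. The coefficients of these $f_i$ in
$y_{W'}$ form the vector $-M_I^{-1}(y_i)_{i\in I}$, so that
\begin{equation*}
  \pair{y_{W'},y_W}=\pm\det M_{I\cup\{0\}}/\det M_I\;.
\end{equation*}
By \eqref{difference}, there is no $I$ for which both determinants are non-zero.

Form the graph on $\{0,\ldots,g\}$, with loops allowed, in which $i$ and $j$ are
joined if $M_{ij}\neq0$. The level of a vertex in the component of $0$ is its
distance from $0$. We claim that no edge or loop has both ends on the same
level. Otherwise, take one on the lowest possible level, and take a loop if that
level has one. Join its ends to $0$ by shortest paths having as many vertices in
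common as possible, and let $J$ be the set of vertices on the two paths. The
paths agree up to some level and are disjoint after it. No further edge runs
between them, by the minimality of the level and the maximality of the overlap.
So the graph induced on $J$ is an odd cycle, possibly a loop, with a tail of
length $\ge0$ ending at $0$.

Consider the class of graphs consisting of odd cycles with a tail and of paths
with an even number of vertices, possibly none. Both $J$ and $J-\{0\}$ belong to
it. Deleting a loopless vertex of degree one together with its neighbour
preserves the class and changes the determinant by a non-zero factor. This
process ends with the empty graph, a loop, or an odd cycle of length at least
$3$, and in the last case the determinant is twice the product of the entries
along the cycle. Thus $M_J$ and $M_{J-\{0\}}$ are both invertible. This
contradiction proves the claim.

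Let $S$ index the $e_i$ with $i$ of odd level and the $f_i$ with $i\neq0$ of
even level. By the claim, $y$ and the images of these vectors lie in the span of
the $\ov{e}_i$ of odd level. The images of the other basis vectors lie in the
span of the remaining $\ov{e}_i$. Hence $\nu_b(S)=g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
The centralizer of $\pi$ in $\operatorname{Sp}(D)$ is a product of general
linear and symplectic groups, so the orbit of $b$ under it is irreducible. The
condition $\nu_b(S)=g$ is closed in $b$. By the lemma, a single $S$ with
$|S|\le g$ satisfies it on the whole orbit. The centralizer contains a group of
signed permutations of $b$ which is transitive, up to sign, on the basis vectors
with any given eigenvalue. All translates of $S$ by this group have $\nu_b=g$,
hence so does their intersection $S_0$. Take for $X$ the span of the $b_i$ with
$i\in S_0$ and for $X'$ the span of the others.
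\end{proof}

Theorem~\ref{mainthm} is now reduced to the next statement, to which the
remaining sections are devoted.

\begin{theorem}\label{locthm}
  If $D$ has a decomposition as in Proposition~\ref{split}, then $A$ has complex
  multiplication over $\Qb$ and ordinary reduction at $p$.
\end{theorem}

\section{An analytic subgroup given by $p$-adic integration}
\label{sec:subgroup}

Let $K_v$ be a finite extension of $\Q_p$ with uniformizer $\varpi$. Let $B$ be
an abelian variety over $K_v$ with good reduction $B_s$, and let $\GG$ be an
extension of $B$ by a vector group. After scaling the vector group, $\GG$ has an
integral model which is an extension of the same kind. Its integral points form
a compact subgroup $\GG^\circ$ of the Berkovich space $\GG^\an$. Torsion points
of order prime to $p$ lie in $\GG^\circ$ and are unramified.

Let $C\subset B_s$ be an abelian subvariety. Write $D(C)\subset D(B)$ for the
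duals of $\hr^1(C/K_v)$ and $\hr^1(B_s/K_v)=\hdr^1(B)$. The canonical map
$B^\natural\to\GG$ induces $D(B)\to\Lie\GG$. The dual of this map sends an
invariant form to its class in $\hdr^1(\GG)=\hdr^1(B)$, see~\cite{Col}. Let
$Y\subset\Lie\GG$ be a subspace of dimension $\delta$ which contains the image
of $D(C)$. Choose a ball $Y^\circ$ around $0$ in $Y$ on which the exponential
converges and is trivial modulo $\varpi$. Finally, let $T$ be the group of
torsion points of $\GG$ of order prime to $p$ whose image in $B$ reduces into
$C$.

\begin{lemma}\label{leaf}
  The set $T+\exp(Y^\circ)$ lies in a compact subset $\KK\subset\GG^\circ$ of an
  analytic subspace $Z\subset\GG^\an$ which has dimension $\delta$ and no
  boundary.
\end{lemma}
\begin{proof}
The tube $]C[$ is an open subgroup of $B^\an$. As $C$ is proper, the de Rham
cohomology of the tube is $\hr^\ast(C/K_v)$, see~\cite{Berth}. Let $V$ be its
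inverse image in $\GG^\an$. If an invariant form $\omega$ kills $Y$, then its
class comes from a class on $B$ which dies on $]C[$. Hence $\omega=df_\omega$
for an analytic function $f_\omega$ on $V$, which we normalize by
$f_\omega(0)=0$.

The function $f_\omega(x+x')-f_\omega(x)-f_\omega(x')$ has zero differential on
$V\times V$. This space is a bundle of affine spaces over $]C\times C[$, and
$\hr^0(C\times C/K_v)=K_v$, so the function vanishes. Thus $f_\omega$ is a
homomorphism. It therefore kills $T$ and $\exp(Y^\circ)$.

Let $Z\subset V$ be the common zero locus of the $f_\omega$. It is smooth of
dimension $\delta$. It has no boundary, being Zariski closed in an open subset
of $\GG^\an$. Take for $\KK$ the intersection of $Z$, $\GG^\circ$ and the
inverse image of the closed tube of radius $|\varpi|$ around $C$.
\end{proof}

Fix a projective embedding of $\GG$. For a finite set
$\Sigma\subset\GG(\C_p)$, let $\operatorname{ev}_H(\Sigma)$ be the matrix of
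values at the points of $\Sigma$ of all monomials of degree $H$. Here the
coordinates of each point are scaled to have maximum absolute value $1$.

\begin{proposition}\label{lowrank}
  There is a constant $c$ with the following property. For all $H,k\ge1$, all
  $t\in\GG^\circ(\C_p)$ and all finite $\Sigma\subset t+T+\exp(Y^\circ)$, the
  matrix $\operatorname{ev}_H(\Sigma)$ is congruent modulo $p^k$ to a matrix of
  rank at most $c(H+k)^\delta$.
\end{proposition}
\begin{proof}
We work over $\C_p$. Given $z\in\KK$, choose a strictly affinoid neighbourhood
$Z'$ of $z$ in $Z$ which lies in a standard affine chart. By Noether
normalization, $\O(Z')$ is finite over a Tate algebra in variables
$u_1,\ldots,u_\delta$. Since $Z$ has no boundary, $z$ is an interior point of
$Z'$ in the sense of~\cite[\S2.5]{Berk}. After subtracting constants from the
$u_i$ we therefore have $|u_i(z)|<\rho$ for some $\rho<1$. Let $Z''\subset Z'$
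be the neighbourhood of $z$ given by $|u_i|\le\rho$.

Any $f\in\O(Z')$ is a combination of fixed module generators, with coefficients
that are power series in the $u_i$ of norm $O(\|f\|)$. Truncating these series
in degree $j$ approximates $f$ on $Z''$ to within $O(\rho^j\|f\|)$, by an
element of a fixed space of dimension $O(j^\delta)$. Finitely many sets $Z''$
cover $\KK$.

The group law of $\GG$ is given by finitely many tuples $a^{(i)}$ of
bihomogeneous polynomials. At each point of $\GG\times\GG$ every tuple either
vanishes or represents the sum, and not all of them vanish. By compactness,
$\max_i\|a^{(i)}\|$ is bounded below on $\GG^\circ\times\GG^\circ$. Sort the
points $t+z$ of $\Sigma$ into boundedly many classes, according to a set $Z''$
containing $z$ and an index $i$ achieving this maximum at $(t,z)$.

On each class, the column of a monomial $\mathbf{m}$ consists of the values of
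the function $z\mapsto\mathbf{m}(a^{(i)}(t,z))$, up to factors of size at most
$c_1^H$ depending only on the row. This function has norm at most $c_1^H$ in
$\O(Z')$, and $c_1$ is independent of $t$. It is now enough to truncate in a
degree $j=O(H+k)$.
\end{proof}

\section{The transcendence estimate}
\label{sec:bound}

We return to $A$ and $P$. The semisimple algebras
\begin{equation*}
  R_0=\End(A_{\Qb})\otimes\Qb\ \subset\
  R=\End(A_s\otimes\ov{\mathbb{F}}_p)\otimes\Qb
\end{equation*}
act on $D$, and $R_0$ preserves $F$. Call a subspace of $D$ \emph{special} if it
is the image of an element of $R$, or equivalently of an idempotent of $R$.
Since $R$ is semisimple, intersections of special subspaces are special.

\begin{definition}
  The \emph{type} of a primitive central idempotent $e$ of $R_0$ is the number
  $\dim e\ft/\dim eD\in[0,1]$. We let $e_\mu$ be the sum of those of type $\mu$,
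  and put $D_\mu=e_\mu D$ and $y_\mu=e_\mu y$.
\end{definition}

A simple algebra has only one simple module, so
\begin{equation}\label{pure}
  \dim e'\ft=\mu\dim e'D\quad\text{for every idempotent } e'\in e_\mu R_0\;.
\end{equation}

\begin{proposition}\label{bound}
  Let $X\subset D_\mu$ be special, and put $w=\dim X$ and $N=\dim D_\mu$. Then
  \begin{equation*}
    \dim\ov{X}\ge\mu w\qquad\text{and}\qquad
    \dim(\ov{X}+\Qb_p\,y_\mu)\ge\mu N\,\frac{w+1}{N+1}\;.
  \end{equation*}
\end{proposition}

We may assume that $\mu N>0$. We prove the two inequalities together, putting
$r=0$ for the first and $r=1$ for the second. With $u$ the dimension on the left
hand side, we must show that $u\ge\mu N(w+r)/(N+r)$.

Write $X=aD$ with $a$ idempotent. Choose a number field $E\subset\Qb$, of degree
$m$, which contains the coefficients of $a$ and $e_\mu$. Let $\tau$ run over the
embeddings of $E$ into $\Qb$, and let $\sigma$ be the given one. Integer
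multiples of $e_\mu$ and $a$ act on $A\otimes\O_E\cong A^m$ and on its reduction
respectively. Let $B$ and $C\subset B_s$ be their images. Over $\Qb_p$ we have
\begin{equation*}
  D(B)=\bigoplus_\tau\tau(e_\mu)D\;,\qquad D(C)=\bigoplus_\tau\tau(a)D\;.
\end{equation*}
Endomorphisms have rational traces on $D$, so all the summands have dimension
$N$, respectively $w$. Thus $2\dim B=mN$ and $2\dim C=mw$.

View $F\cap D_\mu$, placed in the summand $\tau=\sigma$, as a vector subgroup of
$B^\natural$. It is defined over $\Qb$. Put
\begin{equation*}
  \GG=B^\natural/(F\cap D_\mu)\times\prod_{\tau\neq\sigma}\ga^r\;,
  \qquad d=\dim\GG=(m-1)(N+r)+\mu N\;.
\end{equation*}
The ring $\O_E$ acts on $\GG$, through $\tau$ on the factor indexed by $\tau$.
If $r=0$ let $\Gamma=0$. If $r=1$, let $P'\in B$ be the image of $P\otimes1$
under the chosen multiple of $e_\mu$. Lift it to $\gamma\in\GG(\Qb)$ with all
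$\ga$-coordinates equal to $1$, and let $\Gamma=\O_E\gamma$. The group $\O_EP'$
is Zariski dense in $B$, because $(\Z P)^m$ is dense in $A^m$. In both cases
$\Gamma$ is free of rank $mr$.

Let $K$ be a number field over which these objects are defined, and let $v$ be
the place given by $K\subset\Qb_p$. We take $K$ so large that $C$ is defined
over the residue field of $v$. Let $Y\subset\Lie\GG\otimes K_v$ be spanned by
$\log\Gamma$ and the image of $D(C)$. Decomposing it under $\O_E$ we find
\begin{equation}\label{delta}
  \delta=\dim Y=(m-1)(w+r)+u\;.
\end{equation}
After replacing $\gamma$ by a multiple we have $\Gamma\subset\exp(Y^\circ)$.

For a connected algebraic subgroup $\GG'\subset\GG$ with image $B'\subset B$,
put
\begin{equation*}
  \ell(\GG')=2\dim B'+\rk(\Gamma\cap\GG')\;,
\end{equation*}
and let $\kappa=\ell(\GG)/d=m(N+r)/d$.

\begin{lemma}\label{semistable}
  We have $\ell(\GG')\le\kappa\dim\GG'$ for all $\GG'$.
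\end{lemma}
\begin{proof}
The function $\ell-\kappa\dim$ takes finitely many values. It is supermodular
with respect to sums and identity components of intersections. Among the
subgroups where it is maximal there is therefore a largest one, $\GG'$. Non-zero
elements of $\O_E$ are isogenies of $\GG$ preserving $\Gamma$, so they do not
decrease the function. Hence $\GG'$ is $\O_E$-stable.

It follows that $B'$ is cut out by an idempotent $e'\in e_\mu R_0$ with
coefficients in $E$, and $2\dim B'=mN'$ with $N'=\dim e'D$. Since
$\Hom(B'^\natural,\ga)=0$, the group $\GG'$ contains the image of $B'^\natural$.
By \eqref{pure} this image has dimension $(m-1+\mu)N'$. If $\Gamma\cap\GG'=0$ we
are done, as $\kappa\ge m/(m-1+\mu)$. Otherwise $\GG'$ contains a subgroup of
finite index in $\Gamma$. Then $B'=B$, and $\GG'$ maps onto
$\prod_{\tau\ne\sigma}\ga$ by the linear independence of the $\tau$. So
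$\GG'=\GG$, for which equality holds.
\end{proof}

Fix a prime $l\neq p$ and a $\Z$-basis $(\gamma_i)$ of $\Gamma$. For a large
power $n$ of $l$ put
\begin{equation*}
  \Sigma(j)=\Bigl\{x\in\GG(\Qb):\ nx=\sum j_i\gamma_i
  \text{ with integers } 0\le j_i\le jn\Bigr\}\;.
\end{equation*}
This set is stable under the Galois group of $K$. The constants below do not
depend on $n$.

As a torsor over $B$ under a vector group $U$, the variety $\GG$ is the fibre
over $1$ in an extension $\mathcal{E}$ of $\O_B$ by $U\otimes\O_B$. We embed it
in projective space through the projective bundle of lines in $\mathcal{E}$, as
in~\cite{Ser}.

\begin{lemma}\label{heights}
  The points of $\Sigma(d)$ have Weil height $O(\log n)$.
\end{lemma}
\begin{proof}
Give $\mathcal{E}$ an adelic metric and put
$\theta_{v'}(x)=\max(0,\log\|x\|_{v'})$ at each place $v'$. Let $\theta(x)$ be
the usual weighted sum over the places. The Weil height of $x$ is
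$O(1+\theta(x)+\hat h(x))$, where $\hat h(x)$ is a N\'eron-Tate height of its
image in $B$. The latter is bounded on $\Sigma(d)$.

Addition is affine linear on the fibres of $\GG\to B$, and multiplication by $l$
is an affine isomorphism between fibres. Both therefore come from maps of vector
bundles on projective varieties, and
\begin{equation*}
  \theta_{v'}(x+x')\le\max(\theta_{v'}(x),\theta_{v'}(x'))+c_{v'}\;,\qquad
  \theta_{v'}(x)\le\theta_{v'}(lx)+c_{v'}\;.
\end{equation*}
Here $c_{v'}$ depends only on the place of $K$ below $v'$, and vanishes for
almost all of these. A point of $\Sigma(d)$ is reached from $0$ and the
$\gamma_i$ by $O(\log n)$ additions and divisions by $l$.
\end{proof}

\begin{lemma}\label{zeros}
  There is an $\epsilon>0$ such that, for $H=\lfloor\epsilon n^\kappa\rfloor$,
  every form of degree $H$ vanishing on $\Sigma(d)$ vanishes on $\GG$.
\end{lemma}
\begin{proof}
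We use Philippon's zero estimate~\cite[Th\'eor\`eme~2.1]{Phi}, without
multiplicities. It gives a constant $c$, depending only on the embedded group,
with the following property. Let $\Sigma$ be a finite set containing $0$, and
suppose a form of degree $H$ vanishes on all sums of $d$ elements of $\Sigma$
but not on $\GG$. Then for some connected algebraic subgroup $\GG'\neq\GG$, the
image of $\Sigma$ in $\GG/\GG'$ has at most $cH^{\dim\GG/\GG'}$ elements.

Take $\Sigma=\Sigma(1)$. Its image is stable under the $n$-torsion of
$\GG/\GG'$, which has $n^{2\dim B/B'}$ elements. Its multiple by $n$ has at
least $n^{\rk\Gamma-\rk(\Gamma\cap\GG')}$ elements. So the image has at least
$n^{\ell(\GG)-\ell(\GG')}\ge n^{\kappa\dim\GG/\GG'}$ elements, by
Lemma~\ref{semistable}. For small $\epsilon$ this is too many.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bound}]
By \eqref{delta}, the required inequality is equivalent to
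$\kappa\delta\ge m(w+r)$. Suppose it fails, and choose $\eta>0$ with
$(\kappa+\eta)\delta<m(w+r)$. Take $H$ as in Lemma~\ref{zeros} and put
$k=\lceil n^{\kappa+\eta}\rceil$.

Let $L$ be the dimension of the space of forms of degree $H$ modulo those
vanishing on $\GG$. Then $L\asymp H^d\asymp n^{m(N+r)}$. By Lemma~\ref{zeros}
there are monomials $\mathbf{m}_1,\ldots,\mathbf{m}_L$ and points
$x_1,\ldots,x_L\in\Sigma(d)$ with $\Delta=\det(\mathbf{m}_i(x_j))\neq0$. For a
place $v'$ of a finite extension of $K$ containing their coordinates, put
\begin{equation*}
  \|\Delta\|_{v'}=|\Delta|_{v'}\prod_j\|x_j\|_{v'}^{-H}\;,
\end{equation*}
where the norms are now the maximum norms of the coordinates. This is at most
$L!$ if $v'$ is archimedean and at most $1$ otherwise.

Since $\Gamma\subset\exp(Y^\circ)$ and $p\nmid n$, we have
$\Sigma(d)\subset\GG[n]+\exp(Y^\circ)$. The index of $T\cap\GG[n]$ in $\GG[n]$
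is $n^{m(N-w)}$. Apply Proposition~\ref{lowrank} to each coset. We find that
$\operatorname{ev}_H(\Sigma(d))$ is congruent modulo $p^k$ to a matrix of rank
\begin{equation*}
  O\bigl(n^{m(N-w)}k^\delta\bigr)=o(L)\;.
\end{equation*}
For large $n$ all its minors of size $L$ thus have absolute value at most
$p^{-kL/2}$. As $\Sigma(d)$ is Galois stable, this gives
$\|\Delta\|_{v'}\le p^{-kL/2}$ at \emph{every} place $v'$ above $v$. The product
formula and Lemma~\ref{heights} now yield
\begin{equation*}
  \frac{[K_v:\Q_p]}{[K:\Q]}\cdot\frac{kL}{2}\log p\le\log L!+O(LH\log n)\;.
\end{equation*}
Hence $k=O(n^\kappa\log n)$, which is false for large $n$.
\end{proof}

\section{End of the proof}
\label{sec:end}

Let $D=X\oplus X'$ be as in Proposition~\ref{split}, and let $\psi$ be the
projection onto $X$. It is a polynomial in $\pi$ with coefficients in $\Qb$, so
$X$ and $X'$ are special. Frobenius need not commute with the geometric
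endomorphisms of $A$, and we deal with this first.

\begin{lemma}\label{commute}
  The projection $\psi$ commutes with every $e_\mu$.
\end{lemma}
\begin{proof}
Let $\mu_1<\cdots<\mu_q$ be the types that occur. Put
$\varepsilon_i=e_{\mu_1}+\cdots+e_{\mu_i}$ and $D^i=\varepsilon_iD$. The graded
pieces $X_i=e_{\mu_i}(X\cap D^i)$ of $X$ are special, and the $i$-th graded
piece of $\ov{X}$ contains $\ov{X}_i$. The first inequality of
Proposition~\ref{bound} gives
\begin{equation*}
  \dim\ov{X}\ge\sum_i\mu_i\dim X_i
  =\mu_q\dim X-\sum_{i<q}(\mu_{i+1}-\mu_i)\dim(X\cap D^i)\;.
\end{equation*}
The same holds for $X'$, while for $D$ itself it is an equality. Since
$\dim\ov{X}+\dim\ov{X'}=\dim\ft$, we must have
$D^i=(X\cap D^i)\oplus(X'\cap D^i)$ for all $i$. In other words,
$\psi\varepsilon_i=\varepsilon_i\psi\varepsilon_i$.

Embed $\Qb$ in $\C$ and extend the Rosati involution of $\lambda$ antilinearly
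to $R\otimes_{\Qb}\C$. This is a positive involution, and it preserves
$R_0\otimes_{\Qb}\C$. So the central idempotents $\varepsilon_i$ of this
subalgebra are self-adjoint. The adjoint of $\pi$ is $p\pi^{-1}$, so $\pi$ is
normal and $\psi$ is self-adjoint too. Taking adjoints gives
$\varepsilon_i\psi=\varepsilon_i\psi\varepsilon_i=\psi\varepsilon_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{locthm}]
Fix a type $\mu>0$. By the lemma, $D_\mu$ is the direct sum of the special
subspaces $X_\mu=X\cap D_\mu$ and $X'_\mu=X'\cap D_\mu$. By \eqref{splitting} we
have $e_\mu\ft=\ov{X_\mu}\oplus\ov{X'_\mu}$ and $y_\mu\in\ov{X_\mu}$. Put
$N=\dim D_\mu$ and $w=\dim X_\mu$. As $\dim e_\mu\ft=\mu N$, the first
inequality of Proposition~\ref{bound} is an equality for both summands. The
second inequality, applied to $X_\mu$, then reads
\begin{equation*}
  \mu w\ge\mu N\,\frac{w+1}{N+1}\;,
\end{equation*}
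which forces $w=N$. Thus $X$ contains $D_\mu$ for every $\mu>0$, and
\begin{equation*}
  \sum_{\mu>0}\dim D_\mu\le\dim X\le g=\sum_\mu\mu\dim D_\mu\;.
\end{equation*}
Consequently only the types $0$ and $1$ occur, $X=D_1$ and $X'=D_0=F$.

The Hodge subspace is therefore the image of the central idempotent $e_0$. Over
$\C$, its complex conjugate is the image of the conjugate idempotent. So the
Hodge structure on $H_1(A(\C),\Q)$ factors through the multiplicative group of
the centre of $\End(A_{\Qb})\otimes\Q$. The Mumford-Tate group is then a torus,
which means that $A$ has complex multiplication.

Finally, $F$ is a sum of eigenspaces of $\pi$ and is defined over $\Q_p$, so $X$
is defined over $\Q_p$ as well. These two spaces split the filtered Frobenius
module of $A$ into summands with a single Hodge weight each. By weak
admissibility the slopes of $\pi$ are $0$ and $1$, and the reduction is
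ordinary.
\end{proof}

\end{document}
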